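\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[parfill]{parskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Torus}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\imp}{\Rightarrow}
\newcommand{\sk}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SU}{SU}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{Compact group extensions of arbitrary interval exchanges}
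\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every ergodic interval exchange and every compact connected Lie group, almost every cocycle that is constant on the exchanged intervals defines an ergodic skew product. Weak mixing and unique ergodicity pass to almost every such extension as well. This solves two problems of Scheglov. The method also applies to homogeneous spaces of semisimple groups over typical interval exchanges. In contrast, we construct an aperiodic strictly ergodic subshift over which almost no $\SU(2)$-extension of this kind is ergodic.
\end{abstract}

\vspace{0.5cm}

An exchange $T$ of intervals $I_1,\dots,I_d$ and a tuple $A=(A_1,\dots,A_d)$ of elements of a compact group $G$ define the skew product
\begin{equation}\label{eq:star}
T_A(x,g)=(Tx,gA_i)\qquad(x\in I_i,\ g\in G).\tag{$\star$}
\end{equation}
For finite groups its study goes back to Veech \cite{veech69,veech75}, who found that ergodicity can depend on fine arithmetic properties of $T$; see \cite{berthe,ferenczi} for recent work. For compact connected Lie groups Scheglov \cite{scheglov} proved that $T_A$ is weakly mixing if both $T$ and $A$ are typical, extending the abelian case of Avila and Forni \cite{avila}. He asked whether $T$ has to be typical at all. Is $T_A$ ergodic for typical $A$ whenever $T$ is ergodic \cite[Problem~1]{scheglov}? Is it weakly mixing whenever $T$ is \cite[Problem~2]{scheglov}?

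A similar question arises in physics, where the $A_i$ are unitary gates applied in an aperiodic order. Equidistribution of their products, for almost every pair of gates, was proved by Pilatowsky-Cameo, Dag, Ho and Choi \cite{fibonacci} for generalized Fibonacci sequences, which code self-similar exchanges of two intervals. The Thue--Morse sequence is treated in \cite{morphic}.

To our knowledge, the results on (\ref{eq:star}) for connected non-abelian $G$ have so far required $T$ to be typical or self-similar. We answer both of Scheglov's questions affirmatively, with no arithmetic or combinatorial condition on $T$. In fact, for every compact metrizable group, the probability that $T_A$ is ergodic is at least the probability that two random elements generate a dense subgroup.

We build on Schreiber's approach \cite{schreiber} to topological Wiener--Wintner theorems. There, invariant measures of group extensions and uniform convergence of weighted averages are both controlled by the $L^2$ fixed spaces of twisted Koopman operators. The reason is that a twisted invariant vector measure is dominated by an invariant measure, so that its density is a fixed function. To show that these fixed spaces vanish, we test fixed functions on return words, as in Veech's criterion for eigenvalues \cite{veech84}. Like Scheglov, we use that Rauzy induction preserves the Haar measure of $G^d$. What is new is that two return words suffice, and that a connectedness argument produces two frequent ones near every point, for every $T$.

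The first part collects what we need on twisted Koopman operators. The second part contains the solution of the two problems (Theorems~\ref{thm:ergodic} and~\ref{thm:wm}) and a uniform Wiener--Wintner theorem.

The third part concerns lattice quotients of non-compact groups, about which Scheglov asks in \cite[Problem~3]{scheglov}. We treat semisimple groups, but here only over almost every interval exchange.

In the last part we use the domination argument in the opposite direction, to produce fixed functions. This shows that our main theorem does not extend to all aperiodic strictly ergodic subshifts (Theorem~\ref{thm:counter}).

\section{Twisted Koopman operators}

Let $T$ be an invertible ergodic measure preserving transformation of a standard probability space $(X,\mu)$. Let $G$ be a locally compact second countable group with Haar measure $\eta$, normalized if $G$ is compact, and let $\gamma:X\to G$ be measurable. Unless stated otherwise, a representation $\rho$ of $G$ is unitary and strongly continuous on a separable Hilbert space $H$. The \emph{twisted Koopman operator}
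$$V_\rho f(x):=\rho(\gamma(x))f(Tx)$$
is unitary on $L^2(X,H)$. If $f$ is an eigenvector of $V_\rho$, then $\|f(\cdot)\|$ is $T$-invariant and hence constant.

We use the argument of \cite[Lemma~2.6]{schreiber} in the following form.

\begin{lemma}\label{lem:dom}
Let $\dim H<\infty$ and $\lambda\in\Torus$. Let $\mathcal D$ be a $V_\rho$-invariant space of bounded measurable functions that is dense in $L^1(X,H)$. If a linear functional $\Lambda\neq0$ on $\mathcal D$ satisfies
$$|\Lambda(f)|\le\int_X\|f(x)\|\,d\mu(x)\quad\text{and}\quad\Lambda(\lambda V_\rho f)=\Lambda(f)\qquad(f\in\mathcal D),$$
then $\Fix\lambda V_\rho\ne\{0\}$.
\end{lemma}
\begin{proof}
The functional extends to $L^1(X,H)$, so $\Lambda(f)=\sk{f,h}_{L^2}$ for some $0\ne h\in L^\infty(X,H)$. Invariance means that $(\lambda V_\rho)^*h=h$, and $\lambda V_\rho$ is unitary.
\end{proof}

For compact $G$ put $T_\gamma(x,g)=(Tx,g\gamma(x))$. The next result is due to Furstenberg \cite{furstenberg} and Keynes and Newton \cite{keynes}. We give the proof in the spirit of \cite[Section~3]{schreiber}.

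\begin{prop}\label{prop:criterion}
For compact $G$ the following assertions are equivalent.
\begin{enumerate}
\item $\Fix V_\pi=\{0\}$ for every non-trivial irreducible representation $\pi$.
\item $\mu\times\eta$ is the only $T_\gamma$-invariant probability measure with first marginal $\mu$.
\item $\mu\times\eta$ is ergodic for $T_\gamma$.
\end{enumerate}
\end{prop}
\begin{proof}
(1)$\imp$(2): Let $\nu$ be such a measure, $\pi$ non-trivial irreducible and $\|\xi\|=1$. The functional $f\mapsto\int\sk{\pi(g)f(x),\xi}\,d\nu(x,g)$ is $V_\pi$-invariant and dominated by $\mu$, so it vanishes by Lemma~\ref{lem:dom}. Hence $\nu$ and $\mu\times\eta$ agree on all products of a bounded function on $X$ with a matrix element. By the Peter--Weyl Theorem they are equal.

(2)$\imp$(3): The normalized restriction of $\mu\times\eta$ to an invariant set of positive measure has an invariant, absolutely continuous first marginal. This marginal is $\mu$, so the set has full measure.

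(3)$\imp$(1): If $f\in\Fix V_\pi$, then $(x,g)\mapsto\pi(g)f(x)$ is $T_\gamma$-invariant and has integral zero. Hence $f=0$.
\end{proof}

The group $G$ acts by conjugation on the Hilbert--Schmidt operators on $H$. Denote by $\rho^\circ$ the restriction of this representation to the orthogonal complement of its invariant vectors.

\begin{lemma}\label{lem:eigen}
If $\rho$ has no invariant line and $V_\rho$ has an eigenvector, then $\Fix V_{\rho^\circ}\ne\{0\}$.
\end{lemma}
\begin{proof}
Let $f$ be an eigenvector and $Q(x)$ the orthogonal projection onto $\C f(x)$. Then $\rho(\gamma(x))Q(Tx)\rho(\gamma(x))^{-1}=Q(x)$. The component of $Q$ in the space of $\rho^\circ$ is therefore fixed. It is non-zero because $Q(x)$ is not $G$-invariant.
\end{proof}

Now fix a measurable partition $X=X_1\cup\dots\cup X_d$. For $A\in G^d$ let $\gamma_A$ be equal to $A_i$ on $X_i$, and write $T_A$ and $V_{\rho,A}$ for the corresponding skew product and operator. For a word $w=i_1\cdots i_r$ put $|w|=r$ and $w(A)=A_{i_1}\cdots A_{i_r}$. We have to estimate the set
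$$Z_\rho:=\{A\in G^d:\Fix V_{\rho,A}\neq\{0\}\}.$$

\begin{lemma}\label{lem:meas}
The set $Z_\rho$ is an $F_\sigma$. There is a measurable function $(A,x)\mapsto f_A(x)$ from $Z_\rho\times X$ to the unit sphere of $H$ such that $f_A\in\Fix V_{\rho,A}$ for almost every $A\in Z_\rho$.
\end{lemma}
\begin{proof}
Let $P_A$ be the orthogonal projection onto $\Fix V_{\rho,A}$, and let $(\ph_k)$ be dense in $L^2(X,H)$. The Ces\`aro means $\frac1n\sum_{j<n}V_{\rho,A}^j\ph_k$ are continuous in $A$. They converge to $P_A\ph_k$ and have norm at least $\|P_A\ph_k\|$. So $A\mapsto P_A\ph_k$ is Borel and its norm is upper semicontinuous. This gives the first claim. For the second, normalize the first non-zero $P_A\ph_k$ and choose a jointly measurable version.
\end{proof}

Characters need a separate argument in connection with weak mixing.

\begin{lemma}\label{lem:char}
Let $T$ be weakly mixing and $0<\mu(X_1)<1$. For almost every $a\in\Torus^d$ the operator $f\mapsto\gamma_a\cdot f\circ T$ on $L^2(X)$ has no eigenvalue.
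\end{lemma}
\begin{proof}
Consider the set of all $(a,\lambda)\in\Torus^d\times\Torus$ such that $\lambda$ is an eigenvalue for $a$. It is Borel by Lemma~\ref{lem:meas} applied to $\bar\lambda a$, and it is a subgroup because eigenfunctions have constant modulus. By weak mixing it is the graph of a homomorphism $\lambda(\cdot)$ defined on a subgroup $Q\subset\Torus^d$. Both $Q$ and $\lambda(\cdot)$ are Borel by the Lusin--Souslin Theorem.

Suppose that $Q$ has positive measure. Then $Q$ is open, so $Q=\Torus^d$, and $\lambda(\cdot)$ is continuous. Thus $\lambda(z,1,\dots,1)=z^c$ for some $c\in\Z$. With $k:=\mathbf 1_{X_1}-c$ this says that $z^{k}$ is a coboundary for every $z\in\Torus$. By the theorem of Moore and Schmidt \cite{moore}, a $\Z$-valued cocycle with this property is itself a measurable coboundary. The Ergodic Theorem then gives $\int k\,d\mu=0$, that is, $\mu(X_1)\in\Z$. This is a contradiction.
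\end{proof}

\begin{lemma}\label{lem:pairs}
Let $G$ be a compact connected metrizable group or a connected semisimple Lie group. Let $\sigma$ be a finite dimensional representation, not necessarily unitary, without non-zero invariant vectors. For almost every $(g,h)\in G^2$ the operators $\sigma(g)$ and $\sigma(h)$ have no common non-zero fixed vector.
\end{lemma}
\begin{proof}
In the compact case we may replace $G$ by the Lie group $\sigma(G)$. The pairs with a common fixed vector are the zeros of the real analytic function
$$\det\big((\sigma(g)-I)^*(\sigma(g)-I)+(\sigma(h)-I)^*(\sigma(h)-I)\big).$$
A compact connected Lie group \cite{auerbach} and a connected semisimple Lie group \cite{kuranishi} contain a dense subgroup with two generators. So this function does not vanish identically.
\end{proof}

\section{Compact extensions of interval exchanges}\label{sec:iet}

An \emph{interval exchange} is a bijection $T$ of $[0,1)$, together with a partition into intervals $I_1,\dots,I_d$, such that $T$ is an isometry on the interior of each $I_i$. We allow $T$ to reverse orientation and to be continuous at a partition point.

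Let $\mu$ be a non-atomic ergodic probability measure for $T$. The monotone map $x\mapsto\mu([0,x])$ is a measure isomorphism. It conjugates $T$ to an exchange of the images of those $I_i$ that have positive measure, and it carries $\mu$ to Lebesgue measure. The coordinates of $A$ belonging to the other intervals play no role. Up to Proposition~\ref{prop:bound} we may therefore assume that $\mu$ is Lebesgue measure, denoted by $|\cdot|$, and we disregard null sets. Note that almost no point is periodic.

The \emph{itinerary} of $x$ is the sequence of indices of the intervals containing $x,Tx,T^2x,\dots$. The points whose itinerary begins with a word $w$ form an interval $[w]$, on which $T^{|w|}$ is an isometry. For an interval $J$ let $T_J$ be the first return map. The \emph{return word} of $y\in J$ is the initial part of its itinerary whose length is the first return time. Put
$$p_J(w):=\frac{|\{y\in J:\ y\text{ has return word }w\}|}{|J|},$$
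and call $w$ a return word of $J$ if $p_J(w)>0$. We recall a standard fact.

\begin{lemma}\label{lem:entry}
For every interval $J$ of positive length there is $M$ such that almost every orbit enters $J$ within $M$ steps.
\end{lemma}
\begin{proof}
Let $E_0=J$ and $E_{m+1}=T^{-1}E_m\setminus J$. These are disjoint finite unions of intervals, and they cover $[0,1)$ by ergodicity. Let $C$ consist of the endpoints of the intervals $TI_i$ and the images of the endpoints of $J$. There is $m_0$ such that $E_m$ misses $C$ for all $m\ge m_0$. For an open interval $U\subset E_{m_0}$ the sets $T^{-j}U$ are then intervals of length $|U|$ in $E_{m_0+j}$, until one of them lies in $J$. By disjointness this happens after finitely many steps. So $E_m$ is null for large $m$.
\end{proof}

We regard words as elements of the free group $F_d$ and call a tuple of words \emph{primitive} if it is part of a basis. Every basis arises from the standard one by permuting entries, inverting an entry and multiplying one entry by another. If $G$ is unimodular, these operations preserve $\eta^d$. Hence
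\begin{equation}\label{eq:haar}
A\mapsto(w_1(A),\dots,w_d(A))\text{ preserves }\eta^d\text{ for every basis }(w_1,\dots,w_d).
\end{equation}
In particular, if $G$ is compact and $(u,v)$ is primitive, then $(u(A),v(A))$ has distribution $\eta^2$.

\begin{definition}
An interval $J$ is \emph{admissible} if its return words form a primitive tuple $(w_1,\dots,w_k)$ and the points with return word $w_i$ form an interval $J_i$ for each $i$.
\end{definition}

The interval $[0,1)$ is admissible. The next lemma describes one step of Rauzy induction \cite{rauzy}, performed at either end (cf.\ \cite{dolce}), together with its intermediate stages.

\begin{lemma}\label{lem:cut}
Let $J$ be admissible. There is a subinterval $R$ of positive length at the right end of $J$ with the following properties.
\begin{enumerate}
\item If $R'\subset R$ is a subinterval at the right end, then $J\setminus R'$ has at most $d+1$ return words, and any two of them form a primitive pair.
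\item $J\setminus R$ is admissible. It has either fewer return words than $J$, or equally many with larger total length.
\end{enumerate}
The same holds for a subinterval $L$ at the left end, and $L$ and $R$ are disjoint.
\end{lemma}
\begin{proof}
The map $T_J$ is an isometry on each $J_i$, and the intervals $T_JJ_i$ partition $J$. Let $J_\alpha$ be the rightmost of the $J_i$ and $T_JJ_\beta$ the rightmost of their images. If $\alpha=\beta$, then $T_JJ_\alpha=J_\alpha$ and $J_\alpha$ consists of periodic points. So $\alpha\neq\beta$, and in particular $k\ge2$. Put $R:=J_\alpha\cap T_JJ_\beta$.

For $R'$ as in (1), the set $T_J^{-1}R'$ is a subinterval at one end of $J_\beta$. The set $T_JR'$ lies in $T_JJ_\alpha$ and is thus disjoint from $R$. Consequently the return word with respect to $J\setminus R'$ is $w_\beta w_\alpha$ on $T_J^{-1}R'$, and it is unchanged elsewhere. Replacing either $w_\alpha$ or $w_\beta$ by $w_\beta w_\alpha$ keeps the tuple primitive. This proves (1).

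For $R'=R$ we have $R=J_\alpha$ or $R=T_JJ_\beta$, so at least one of $w_\alpha,w_\beta$ disappears. This proves (2). The left end is symmetric. Finally, $L$ and $R$ lie in the leftmost and the rightmost $J_i$, respectively, and $k\ge2$.
\end{proof}

The following proposition replaces the usual recurrence assumption on the renormalization of $T$.

\begin{prop}\label{prop:two}
For every $x\in[0,1]$ and $t_0\in(0,1)$ there are an interval $J$ with $x\in\overline J$ and $0<|J|\le t_0$, and a primitive pair $(u,v)$, such that
$$p_J(u)\ge\frac1{3d}\quad\text{and}\quad p_J(v)\ge\frac1{3d}.$$
\end{prop}
\begin{proof}
Start with $J^0=[0,1)$. Given an admissible $J^n$ with $x\in\overline{J^n}$, remove one of the disjoint intervals $L,R$ of Lemma~\ref{lem:cut} in such a way that $x$ stays in the closure, and call the result $J^{n+1}$. The number of return words can drop only finitely often, so their total length tends to infinity. If $\bigcap_nJ^n$ had positive length, Lemma~\ref{lem:entry} would bound the lengths of all these words. Hence $|J^n|\to0$.

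Removing the pieces gradually, we obtain nested intervals $J(t)$ of length $t\in(0,1]$ with $x\in\overline{J(t)}$. Each of them has at most $d+1$ return words, any two of which form a primitive pair. For a word $w$ of length $r$, the points of $J(t)$ with return word $w$ form the set
$$E_t(w)=\big([w]\cap J(t)\cap T^{-r}J(t)\big)\setminus\bigcup_{0<j<r}T^{-j}J(t).$$
So $t\mapsto p_{J(t)}(w)$ is continuous, and the sets
$$O_w:=\{t\in(0,t_0]:p_{J(t)}(w)>2/3\}$$
are pairwise disjoint and relatively open in $(0,t_0]$.

Suppose that they cover $(0,t_0]$. By connectedness, $O_w=(0,t_0]$ for one word $w$. Let $\phi$ be the isometry of $\R$ that agrees with $T^{|w|}$ on $[w]$. It maps $E_t(w)\subset J(t)$ into $J(t)$ for all small $t$. Hence $\phi(x)=x$ and $\phi^2=\mathrm{id}$. Both $E_t(w)$ and its image fill more than two thirds of $J(t)$. So there is a set of positive measure of points $y\in E_t(w)$ with $\phi(y)\in E_t(w)$. These points satisfy $T^{2|w|}y=y$, which is impossible.

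Thus there is $t\le t_0$ with $p_{J(t)}(w)\le2/3$ for all $w$. The most frequent return word of $J(t)$ has frequency at least $1/(d+1)$. The others, of which there are at most $d$, have total frequency at least $1/3$.
\end{proof}

Frequent return words almost fix the value of a fixed function.

\begin{lemma}\label{lem:density}
Let $\rho$ be a representation of a locally compact second countable group $G$. For almost every $x$ and almost every $A\in Z_\rho$ there is a unit vector $\xi\in H$ with the following property. If $x\in\overline{J_n}$, $|J_n|\to0$ and $\inf_np_{J_n}(w_n)>0$, then $\rho(w_n(A))\xi\to\xi$.
\end{lemma}
\begin{proof}
Take $f_A$ from Lemma~\ref{lem:meas}. By Lebesgue's Differentiation Theorem and Fubini's Theorem, almost every $x$ is a Lebesgue point of $f_A$ for almost every $A\in Z_\rho$. Put $\xi=f_A(x)$. If $y\in J$ has return word $w$, then $f_A(y)=\rho(w(A))f_A(T_Jy)$, and so
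$$\|\rho(w(A))\xi-\xi\|\le\|\xi-f_A(T_Jy)\|+\|f_A(y)-\xi\|.$$
Averaging over these $y$ and using that $T_J$ preserves Lebesgue measure, we get
$$\|\rho(w(A))\xi-\xi\|\le\frac{2}{p_J(w)}\cdot\frac1{|J|}\int_J\|f_A(y)-\xi\|\,dy.$$
Along $(J_n,w_n)$ the right hand side tends to zero.
\end{proof}

Let $N_\rho$ be the set of $(g,h)\in G^2$ such that $\rho(g)$ and $\rho(h)$ have a common non-zero fixed vector.

\begin{prop}\label{prop:bound}
If $G$ is compact and $\rho$ is finite dimensional, then $\eta^d(Z_\rho)\le\eta^2(N_\rho)$.
\end{prop}
\begin{proof}
The function
$$\Delta(g,h):=\min_{\|\xi\|=1}\big(\|\rho(g)\xi-\xi\|+\|\rho(h)\xi-\xi\|\big)$$
is continuous and has zero set $N_\rho$. Fix one point $x$ for which the conclusion of Lemma~\ref{lem:density} holds for almost every $A\in Z_\rho$. Proposition~\ref{prop:two} with $t_0\to0$ gives primitive pairs $(u_n,v_n)$, which do not depend on $A$, such that $\Delta(u_n(A),v_n(A))\to0$ for almost every $A\in Z_\rho$. For $\e>0$, Fatou's Lemma and (\ref{eq:haar}) yield
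$$\eta^d(Z_\rho)\le\liminf_n\,\eta^d\{A:\Delta(u_n(A),v_n(A))<\e\}=\eta^2\{\Delta<\e\}.$$
Now let $\e\downarrow0$.
\end{proof}

We can now answer the first question.

\begin{thm}\label{thm:ergodic}
Let $T$ be an exchange of $d$ intervals, $\mu$ a non-atomic ergodic probability measure for $T$, and $G$ a compact metrizable group. Then
$$\eta^d\{A:\ \mu\times\eta\text{ is ergodic for }T_A\}\ \ge\ \eta^2\{(g,h):\ \overline{\langle g,h\rangle}=G\}.$$
If $G$ is connected, then $\mu\times\eta$ is ergodic for all $A$ in a dense $G_\delta$ subset of $G^d$ of full Haar measure. For these $A$ it is the only $T_A$-invariant probability measure with first marginal $\mu$.
\end{thm}
\begin{proof}
Enumerate the non-trivial irreducible representations, and let $\rho_k$ be the direct sum of the first $k$. By Proposition~\ref{prop:criterion}, the non-ergodic tuples form the increasing union of the sets $Z_{\rho_k}$. Each $N_{\rho_k}$ consists of pairs that do not generate a dense subgroup. So the inequality follows from Proposition~\ref{prop:bound}.

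If $G$ is connected, each $N_{\rho_k}$ is null by Lemma~\ref{lem:pairs}. Hence each $Z_{\rho_k}$ is a null set, and it is an $F_\sigma$ by Lemma~\ref{lem:meas}. The last assertion is Proposition~\ref{prop:criterion}(2).
\end{proof}

For $d=2$ the inequality is an equality, since $T_A$ can only be ergodic if the $A_i$ generate a dense subgroup. The second question is answered as follows.

\begin{thm}\label{thm:wm}
Let $T$ and $\mu$ be as in Theorem~\ref{thm:ergodic}, and let $G$ be compact, connected and metrizable. If $T$ is weakly mixing, then so is $T_A$ for almost every $A\in G^d$. If $G$ has no non-trivial character, then for arbitrary $T$ and almost every $A$ all eigenfunctions of $T_A$ are eigenfunctions of $T$.
\end{thm}
\begin{proof}
Let $F\circ T_A=\lambda F$. For an irreducible representation $\pi$ and a vector $\xi$, the function
$$f(x)=\int_GF(x,g)\,\pi(g)^{-1}\xi\,d\eta(g)$$
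satisfies $V_{\pi,A}f=\lambda f$ by the invariance of $\eta$. If these functions vanish for all non-trivial $\pi$, then $F$ depends only on $x$. It therefore suffices to show, for each non-trivial $\pi$, that $V_{\pi,A}$ has no eigenvalue for almost every $A$.

If $\dim\pi\ge2$, then $Z_{\pi^\circ}$ is null by Proposition~\ref{prop:bound} and Lemma~\ref{lem:pairs}, and we apply Lemma~\ref{lem:eigen}. This does not use weak mixing.

If $\pi$ is a non-trivial character, it maps $G$ onto $\Torus$, so $(\pi(A_i))_i$ is Haar distributed in $\Torus^d$. At least two of the intervals have positive measure, and Lemma~\ref{lem:char} applies.
\end{proof}

For uniquely ergodic $T$ the domination argument of \cite{schreiber} gives convergence at every point.

\begin{cor}\label{cor:uniform}
Let $T$ be an interval exchange without periodic points that has a unique invariant probability measure $\mu$. Let $G$ be compact, connected and metrizable. For almost every $A\in G^d$ the following assertions hold.
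\begin{enumerate}
\item $T_A$ is uniquely ergodic, and $\frac1n\sum_{j<n}F\circ T_A^j\to\int F\,d(\mu\times\eta)$ uniformly for every $F\in C([0,1]\times G)$.
\item For every irreducible $\pi$ with $\dim\pi\ge2$ and every $f\in C([0,1],H)$,
$$\lim_{n\to\infty}\ \sup_{\lambda\in\Torus}\ \sup_{x\in[0,1)}\Big\|\frac1n\sum_{j<n}\lambda^jV_{\pi,A}^jf(x)\Big\|=0.$$
\end{enumerate}
\end{cor}
\begin{proof}
Let $\nu$ be a weak$^*$ limit of uniform distributions on orbit segments of $T$ whose lengths tend to infinity. Fix $c\in[0,1]$ and $M\in\N$. For small $s$, each $T^j$ with $1\le j\le M$ is an isometry on $(c,c+s)$ and is not the identity there. Decreasing $s$, we see that $(c,c+s)$ is disjoint from its first $M$ images. The same holds for $(c-s,c)$, so $\nu(\{c\})\le2/M$. Thus $\nu$ has no atoms. It is therefore invariant and equals $\mu$. It follows that the Birkhoff averages of every bounded function with finitely many discontinuities converge uniformly to its integral.

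Let $\mathcal D$ be the space of $H$-valued functions of this kind, and let $V=V_{\pi,A}$ with $\pi$ non-trivial irreducible. Suppose that there are $n_k\to\infty$, points $x_k$, numbers $\lambda_k\in\Torus$ and unit vectors $\xi_k$ such that the functionals
$$\Lambda_k(\ph):=\frac1{n_k}\sum_{j<n_k}\sk{\lambda_k^jV^j\ph(x_k),\xi_k}\qquad(\ph\in\mathcal D)$$
satisfy $\inf_k|\Lambda_k(f)|>0$ for some $f\in\mathcal D$. Along a subnet, $\lambda_k\to\lambda$ and $\Lambda_k\to\Lambda\ne0$ pointwise. By the first paragraph $|\Lambda(\ph)|\le\int\|\ph\|\,d\mu$, and clearly $\Lambda(\lambda V\ph)=\Lambda(\ph)$. So $\Fix\lambda V\neq\{0\}$ by Lemma~\ref{lem:dom}.

For almost every $A$ and all $\pi$ with $\dim\pi\ge2$ this is excluded by the proof of Theorem~\ref{thm:wm}, which gives (2). For $\lambda_k=1$ it is excluded for all non-trivial $\pi$ by Theorem~\ref{thm:ergodic}. This gives the convergence in (1) for $F(x,g)=\sk{\pi(g)f(x),\xi}$. Together with the continuous functions of $x$ alone, these functions span a dense subspace of $C([0,1]\times G)$. Unique ergodicity follows from the uniform convergence.
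\end{proof}

\begin{remark}
Theorem~\ref{thm:ergodic} applied to $G\times G$ shows that, for connected $G\neq\{1\}$, the cocycles $\gamma_A$ and $\gamma_B$ are not cohomologous for almost every $(A,B)$. Indeed, a solution $b$ of $\gamma_A(x)b(Tx)=b(x)\gamma_B(x)$ yields the non-constant invariant function $(x,g,h)\mapsto g\,b(x)h^{-1}$. For typical $T$ this is proved in \cite{scheglov}.
\end{remark}

\section{Homogeneous extensions}

For non-compact groups the Haar measure is infinite, and our argument needs a whole basis of frequent return words. In this section $\mu$ is Lebesgue measure.

\begin{definition}
An ergodic exchange of $d$ intervals is \emph{balanced} if there are $\delta>0$ and a set of positive measure of points $x$ with the following property. There are arbitrarily short intervals $J$ with $x\in\overline J$ and bases $(w_1,\dots,w_d)$ of $F_d$ such that $p_J(w_i)\ge\delta$ for all $i$.
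\end{definition}

For $d=2$ every ergodic exchange is balanced, by Proposition~\ref{prop:two}.

\begin{lemma}
For every irreducible permutation and almost every length vector, the corresponding orientation preserving exchange is balanced.
\end{lemma}
\begin{proof}
Repeated removal of $R$ is the Rauzy--Veech induction. It produces admissible intervals $I^n$ with left endpoint $0$. Let $\ell^n$ and $h^n$ be the vectors of the lengths of their subintervals and of their return words. The steps from $n$ to $n'$ follow a path in the Rauzy diagram, whose non-negative integer matrix $B$ satisfies $h^{n'}=Bh^n$ and $\ell^n=B^\top\ell^{n'}$.

We use the following results of Masur and Veech \cite{masur,veech82}; see also \cite{viana}. For almost every length vector $T$ is ergodic, every $I^n$ has $d$ return words, and every finite path in the Rauzy diagram is followed infinitely often. Moreover, there is a closed path whose matrix $B$ has positive entries.

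Let this path have $m$ steps, and let $b$ be the largest entry of $B$. There are infinitely many $n$ such that it is followed three times in a row, starting at step $n-m$. Put $I'=I^{n+m}$.

The relation $\ell^{n+m}=B^\top\ell^{n+2m}$ shows that each return word $w_i$ of $I'$ has frequency at least $1/(db)$. The relation $\ell^n=B^\top\ell^{n+m}$ shows that $|I'|\ge|I^n|/(db)$ and that $I'$ lies in the leftmost subinterval of $I^n$. Let $w$ be the return word of that subinterval. From $h^n=Bh^{n-m}$ and Kac's formula $\sum_i\ell_i^nh_i^n=1$ we get $|w|\,|I^n|\ge1/b$.

So the sets $T^jI'$ with $0\le j<|w|$ are disjoint intervals of total length at least $1/(db^2)$. If $q$ is the prefix of $w$ of length $j$, the return words of $T^jI'$ are the $q^{-1}w_iq$, with the same frequencies as the $w_i$. They again form a basis. The points lying in such an interval for infinitely many $n$ have measure at least $1/(db^2)$.
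\end{proof}

\begin{prop}\label{prop:semisimple}
Let $T$ be balanced, $G$ a connected semisimple Lie group with finite centre, and $\rho$ a representation without non-zero invariant vectors. Then $Z_\rho$ is a Haar null set.
\end{prop}
\begin{proof}
The projections onto the fixed spaces of the simple factors of $G$ commute with each other and with $\rho(G)$. Decomposing $H$ accordingly and passing to quotients of $G$, we may assume that no simple factor has a non-zero fixed vector. If $G$ is compact, Theorem~\ref{thm:ergodic} and Proposition~\ref{prop:criterion} apply to the irreducible components of $\rho$. So let $G$ be non-compact. By the Howe--Moore Theorem \cite{howe}, all matrix coefficients of $\rho$ then vanish at infinity.

Let $C\subset G^d$ be the set of tuples contained in a compact subgroup. We claim that $C$ is null. Let $\sigma$ be the representation of $G$ on an invariant complement of the $\Ad G$-invariant forms, in the space of symmetric bilinear forms on the Lie algebra. A compact subgroup fixes a positive definite form. This form is not $\Ad G$-invariant, because $G$ is non-compact with finite centre. So the subgroup fixes a non-zero vector of $\sigma$, and Lemma~\ref{lem:pairs} proves the claim.

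Choose a point $x$ as in the definition of balancedness for which Lemma~\ref{lem:density} holds for almost every $A\in Z_\rho$. Let $\Phi_n:G^d\to G^d$ be the maps (\ref{eq:haar}) given by the bases attached to a sequence of intervals shrinking to $x$. For almost every $A\in Z_\rho$, the entries $g$ of $\Phi_n(A)$ satisfy $\|\rho(g)\xi-\xi\|\to0$, with a unit vector $\xi$ depending only on $A$. Since matrix coefficients vanish at infinity, the sequence $(\Phi_n(A))$ is relatively compact and the stabilizer of $\xi$ is compact. Hence all its limit points lie in $C$.

Let $O\supset C$ be open. Then $\Phi_n(A)\in O$ for all large $n$, for almost every $A\in Z_\rho$. Fatou's Lemma and (\ref{eq:haar}) give $\eta^d(Z_\rho)\le\eta^d(O)$, and the right hand side can be made arbitrarily small.
\end{proof}

\begin{thm}
Let $T$ be balanced. Let a connected semisimple Lie group $G$ with finite centre act on the right on a standard probability space $Y$, ergodically and preserving the measure; for instance, let $Y=\Gamma\backslash G$ for a lattice $\Gamma$. For almost every $A\in G^d$, all eigenfunctions of $(x,y)\mapsto(Tx,y\gamma_A(x))$ are eigenfunctions of $T$. In particular this skew product is ergodic, and it is weakly mixing if $T$ is.
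\end{thm}
\begin{proof}
Let $\rho$ be the representation of $G$ on the functions of mean zero in $L^2(Y)$. On the orthogonal complement of the functions of $x$, the Koopman operator of the skew product is $V_{\rho,A}$. Since $G$ has no non-trivial character, $\rho$ has no invariant line. By Lemma~\ref{lem:eigen}, $V_{\rho,A}$ has no eigenvector unless $A\in Z_{\rho^\circ}$. This set is null by Proposition~\ref{prop:semisimple}.
\end{proof}

\section{Non-ergodic extensions of a subshift}

For $G=\Torus$ almost every step cocycle is ergodic over \emph{any} ergodic base. Indeed, the coboundaries form a Borel subgroup of $\Torus^d$. It is proper, since it contains only countably many constant tuples, and hence it is null. One might expect the same for all compact connected groups once the base is aperiodic. We show that this fails for $G=\SU(2)$.

In an eigenbasis of a non-central element $g\in\SU(2)$ we write
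\begin{equation}\label{eq:basis}
g=\begin{pmatrix}z&0\\0&\bar z\end{pmatrix},\qquad h=\begin{pmatrix}\alpha&\beta\\-\bar\beta&\bar\alpha\end{pmatrix}.
\end{equation}
The number $\beta(g,h):=|\beta|=\|gh-hg\|/\|g-g^{-1}\|$ does not depend on the basis. The next lemma makes it small by means of words without inverses. Its mechanism is akin to the long stretches of almost periodic behaviour of Thue--Morse products found in \cite{morphic}.

\begin{lemma}\label{lem:word}
Let $m$ be a probability measure on $\SU(2)^2$ such that $g$ has infinite order for $m$-almost every $(g,h)$. For every $\e\in(0,1)$ there is a word $D$ in two letters $a,b$, without inverses and containing $b$, such that
$$m\{(g,h):\beta(g,D(g,h))\ge\e\}<\e.$$
\end{lemma}
\begin{proof}
Fix $(g,h)$ as in (\ref{eq:basis}). Let $z_0,z_1,\dots$ be independent and uniformly distributed on $\Torus$, and put
$$h_0=h,\qquad h_{i+1}=h_i\operatorname{diag}(z_i,\bar z_i)\,h_i.$$
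If $(\alpha_i,\beta_i)$ is the first row of $h_i$, then $\beta_{i+1}=2\beta_i\Re(\alpha_iz_i)$. Write $\alpha_i=|\alpha_i|\omega_i$ with $\omega_i\in\Torus$ depending only on $z_0,\dots,z_{i-1}$. The variables $Y_i:=\log|2\Re(\omega_iz_i)|$ are independent and identically distributed. They have mean $\int_\Torus\log|1+z|\,dz=0$ and finite positive variance.

Since $|\alpha_i|\le1$ and $|\beta_i|\le1$, we have
$$\log|\beta_k|\le Y_{k-1}+Y_{k-2}+\dots+Y_l\qquad\text{for all }l<k.$$
So the probability that $|\beta_k|\ge\e$ is at most the probability $r_k$ that a random walk with steps $Y_i$ stays in $[\log\e,\infty)$ for $k$ steps. Such a walk is almost surely unbounded below, so $r_k\to0$. Note that $r_k$ does not depend on $(g,h)$. Fix $k$ with $r_k<\e$.

Now let $j_0,\dots,j_{k-1}$ be independent and uniform in $\{1,\dots,L\}$, and define random words by $D_0=b$ and $D_{i+1}=D_ia^{j_i}D_i$. If $g$ has infinite order, then $(z^{j_i})_{i<k}$ converges in distribution to $(z_i)_{i<k}$ as $L\to\infty$. The event $|\beta_k|\ge\e$ is closed in $\Torus^k$. Hence the probability that $\beta(g,D_k(g,h))\ge\e$ has upper limit at most $r_k$. By Fatou's Lemma and Fubini's Theorem, for large $L$ some choice of the $j_i$ gives the required word $D=D_k$.
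\end{proof}

\begin{thm}\label{thm:counter}
There is an infinite, minimal and uniquely ergodic subshift $K\subset\{1,2\}^\Z$, with shift $T$ and invariant measure $\mu$, such that for almost every $A\in\SU(2)^2$ the skew product $(x,g)\mapsto(Tx,gA_{x_0})$ is not ergodic with respect to $\mu\times\eta$.
\end{thm}
\begin{proof}
For a non-empty word $w$ and $r\ge1$, the analytic equation $w(A)^r=1$ fails if $A_1=A_2$ has infinite order. So for almost every $A$ all the $w(A)$ have infinite order. For non-central $g$, the rotation $\Ad g$ of $\mathfrak{su}(2)\cong\R^3$ is non-trivial. Its axis is spanned by $g-g^{-1}$, and we call it the axis of $g$.

\emph{Construction.} Let $\e_n=2^{-n-2}$, $P_0=1$ and $Q_0=2$. Given words $P_n$ and $Q_n$, apply Lemma~\ref{lem:word} with $\e_n^2$ to the distribution of $(P_n(A),Q_n(A))$. Substituting $P_n,Q_n$ for $a,b$ in the resulting word gives a word $W_n$. Put
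$$P_{n+1}=P_n^{k_n}W_n,\qquad Q_{n+1}=P_n^{k_n+1}W_n,$$
where $k_n\ge2$ is chosen such that
\begin{enumerate}
\item[(i)] $|P_n|+|W_n|\le\e_n|P_{n+1}|$,
\item[(ii)] the axes of $P_n(A)$ and $P_{n+1}(A)$ make an angle of at most $\e_n$, for all $A$ outside a set of measure at most $3\e_n$.
\end{enumerate}
To see that this is possible, write $g=P_n(A)$ and $h=W_n(A)$ as in (\ref{eq:basis}). The angle between the axes of $g$ and $g^kh$ has tangent $|\beta|/|\Im(z^k\alpha)|$. Outside a set of measure $\e_n^2$ we have $|\beta|<\e_n^2$, and then $|\alpha|\ge1/2$. For such $A$, the proportion of $k\in(L,2L]$ with $|\Im(z^k\alpha)|\le\e_n$ has upper limit at most $\frac2\pi\arcsin(2\e_n)\le2\e_n$ as $L\to\infty$. Averaging over $k$ shows that (ii) holds for arbitrarily large $k_n$, and (i) holds for all large $k_n$.

Let $K$ consist of all sequences whose finite subwords occur in some $P_n$.

\emph{Minimality and unique ergodicity.} Every subword of a point of $K$ occurs in a concatenation of the words $P_{n+1}$ and $Q_{n+1}$. Both contain $P_n$, so $K$ is minimal.

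Let $x^{(n)}$ be the periodic sequence $\cdots P_n.P_n\cdots$, and let $\mu_n$ be the invariant probability measure on its orbit. Let $\ph$ with $|\ph|\le1$ depend only on the coordinates $0,\dots,|P_n|-1$. Consider the average of $\ph$ along a block $P_{n+1}$ or $Q_{n+1}$ in any sequence. All but the last $|P_n|+|W_n|$ terms agree with those along $x^{(n)}$, and they make up a whole number of periods. By (i) the average differs from $\int\ph\,d\mu_n$ by at most $2\e_n$. Hence every invariant probability measure $\mu$ on $K$ satisfies $|\int\ph\,d\mu-\int\ph\,d\mu_n|\le2\e_n$. It follows that $\mu$ is unique and that $\mu_n\to\mu$ weakly$^*$.

\emph{$K$ is infinite.} Two non-commuting words generate a free semigroup \cite[Chapter~1]{lothaire}. Moreover, $a^kD$ and $a^{k+1}D$ do not commute if $D$ contains $b$. By induction, $P_n$ and $Q_n$ never commute.

Suppose that $K$ is an orbit of least period $r$, and take $n$ with $|P_{n-1}|\ge r$. Both $P_n$ and $Q_n$ begin with $P_{n-1}$, and both are followed by one of these two words somewhere in $P_{n+2}$. Two occurrences of $P_{n-1}$ in a point of $K$ differ by a multiple of $r$, so $r$ divides $|P_n|$ and $|Q_n|$. Then $P_n$ and $Q_n$ are powers of their common prefix of length $r$, which is a contradiction.

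\emph{A twisted invariant functional.} By (ii) and the Borel--Cantelli Lemma, for almost every $A$ there are $n_0\ge1$ and unit vectors $\xi_n$ on the axes of the $P_n(A)$ such that $\|\xi_{n+1}-\xi_n\|\le\e_n$ for $n\ge n_0$. Fix such an $A$. Let $\pi$ be the complexification of $\Ad$, which is irreducible, and let $V=V_{\pi,A}$ act on $\mathcal D=C(\{1,2\}^\Z,\C^3)$. For $n\ge n_0$ put
$$\Lambda_n(f):=\frac1{|P_n|}\sum_{j<|P_n|}\sk{V^jf(x^{(n)}),\xi_n}\qquad(f\in\mathcal D).$$
Since $\pi(P_n(A))$ fixes $\xi_n$, the summand is $|P_n|$-periodic in $j$. Therefore
\begin{equation}\label{eq:inv}
\Lambda_n(Vf)=\Lambda_n(f)\quad\text{and}\quad|\Lambda_n(f)|\le\int\|f\|\,d\mu_n.
\end{equation}
Let $\|f\|_\infty\le1$, and let $f$ depend only on the coordinates $0,\dots,|P_n|-1$. Then $V^jf(x^{(n+1)})=V^jf(x^{(n)})$ for $j<(k_n-1)|P_n|$. Replacing $\xi_{n+1}$ by $\xi_n$ and using (i), we obtain
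\begin{equation}\label{eq:cauchy}
|\Lambda_{n+1}(f)-\Lambda_n(f)|\le\|\xi_{n+1}-\xi_n\|+2\e_n\le3\e_n.
\end{equation}

Let $U$ be the shortest word of which $P_{n_0}$ is a power. A power of the rotation $\Ad U(A)$ is a non-trivial rotation about $\xi_{n_0}$, so $\pi(U(A))$ fixes $\xi_{n_0}$. The points $T^jx^{(n_0)}$ with $0\le j<|U|$ are distinguished by their coordinates $0,\dots,|U|-1$. We can therefore choose $f$, depending only on these coordinates and with $\|f\|_\infty\le1$, such that $V^jf(x^{(n_0)})=\xi_{n_0}$ for $0\le j<|U|$. This identity then holds for all $j\ge0$, so $\Lambda_{n_0}(f)=1$. By (\ref{eq:cauchy}),
$$|\Lambda_n(f)|\ge1-3\sum_{l\ge n_0}\e_l\ge\frac14\qquad(n\ge n_0).$$

Let $\Lambda$ be a weak$^*$ limit point of $(\Lambda_n)$. It is non-zero, and by (\ref{eq:inv}) it is $V$-invariant and dominated by $\mu=\lim\mu_n$. Lemma~\ref{lem:dom} gives $\Fix V_{\pi,A}\ne\{0\}$ in $L^2(K,\C^3,\mu)$. By Proposition~\ref{prop:criterion} the skew product is not ergodic.
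\end{proof}

We do not know whether such subshifts exist for $\SU(N)$ with $N\ge3$.

\end{document}
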